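# Integration is definable in matrix algebras: sharp geodesic concavity and a de Bruijn identity for free entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jekel proved geodesic concavity, an evolution variational inequality and a chain rule for a free entropy defined in a language enlarged by a filtration and a Brownian motion. We show that the enlargement can be eliminated. Haar integrals, Gaussian integrals and free energies of formulas over $M_n$ are uniformly approximable by ordinary formulas. We then prove the three theorems for ordinary types, the first two in a stronger form with the optimal dimension. Finally, we prove a de Bruijn identity whose score is a conditional expectation onto the definable closure. It gives an exact formula for the gap between Voiculescu's two free entropies.

## 1. Introduction

### 1.1 Setting

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$, and let $\mathcal Q=\prod_{n\to\mathcal U}M_n$ be the tracial ultraproduct. Limits in $n$ are along $\mathcal U$ unless we write $n\to\infty$. Tuples are self-adjoint unless stated otherwise; a non-self-adjoint variable counts as two.

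Let $H_n^m=(M_n)_{\rm sa}^m$, with inner product $\langle X,Y\rangle=\sum_j\operatorname{tr}_n(X_jY_j)$ and the associated Lebesgue measure. Put $\|X\|_1=\sum_j\operatorname{tr}_n|X_j|$, $\|X\|_\infty=\max_j\|X_j\|$ and $B_R=\{\|X\|_\infty\le R\}$. Normalize volume and differential entropy by
$$v_n(A)=n^{-2}\log\operatorname{vol}A+m\log n,\qquad h_n(X)=n^{-2}h(X)+m\log n .$$
*Truncation at $R$* means applying $t\mapsto\max(-R,\min(t,R))$ to each coordinate. It is the nearest-point projection onto $B_R$. Let $S_n$ be a GUE tuple, with density $(n^2/2\pi)^{mn^2/2}e^{-n^2\|X\|_2^2/2}$, and let $\hat S_n$ be its truncation at $3$. By Wigner's theorem, $\mathbb E\|S_n-\hat S_n\|_2^2\to0$ as $n\to\infty$.

A *formula* is built from real parts of traces of $*$-polynomials, using continuous functions and suprema and infima over operator-norm balls. The *type* of a tuple $x$ in $\mathcal Q$ is the map $\varphi\mapsto\varphi(x)$ on formulas. Write $x\equiv x'$ for equality of types, and $x\equiv_yx'$ for $(x,y)\equiv(x',y)$.

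Let $x$ be an $m$-tuple and $R>\|x\|_\infty$. Let $y$ be an at most countable tuple with a coordinatewise bounded lift $(Y_n)$. Define
$$\chi(x\mid y)=\inf_{\Phi,\varepsilon}\ \lim_n v_n\big\{X\in B_R:\ |\varphi(X,Y_n)-\varphi(x,y)|<\varepsilon\ \text{ for all }\varphi\in\Phi\big\},\tag{1}$$
where $\Phi$ ranges over finite sets of formulas. Lemma 3.1 shows that the choices do not matter. For empty $y$ this is Jekel's entropy of full types $\chi^{\mathcal U}_{\rm full}$ [J1]. Using only moments in (1) gives Voiculescu's microstates entropy [V1] along $\mathcal U$, which we denote by $\chi_V^{\mathcal U}$. Put
$$N(x)=e^{\chi(x)/m},\qquad d_W(x,y)=\inf\{\|x'-y'\|_2:\ x'\equiv x,\ y'\equiv y\}.$$
A pair $(x,y)$ is *optimal* if $\|x-y\|_2=d_W(x,y)$.

### 1.2 Previous results

For ordinary types, Jekel [J3] proved that $\chi$ is locally Lipschitz in the interior of a geodesic $x_t=(1-t)x_0+tx_1$, and that
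$$N(x_t)\ge\max\{(1-t)N(x_0),\ tN(x_1)\}.$$
He left concavity, and even semiconcavity, open.

In [J4] he introduced *chronological* types and their entropy $\chi^{\mathcal U}_{\rm chron}$. For these he proved geodesic concavity, a dimension-free evolution variational inequality (EVI) and a chain rule. The obstacle for ordinary types was the question whether the type of $x$ determines the type of its heat evolution. It is described in [J4, §1.2] as seeming "out of reach by current methods".

Biane, Capitaine and Guionnet [BCG] proved that microstates free entropy is at most the non-microstates entropy $\chi^*$ of [V2]. OpenAI [O] showed that the inequality can be strict at finite entropy. Jekel [J5] gave a variant of that example and exhibited a gap between free Fisher information and the limit of classical Fisher information.

### 1.3 New results

Call a sequence $f=(f_n)$ of continuous real functions of finitely many $n\times n$ matrices *definable* if, for all $R,\varepsilon>0$, there is a formula $\psi$ with
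$$\limsup_{n\to\infty}\ \sup_{\|Y\|_\infty\le R}|f_n(Y)-\psi(Y)|\le\varepsilon .$$
Then $f(y):=\lim_nf_n(Y_n)$ depends only on the type of $y$, and depends on it continuously on bounded sets.

**Theorem A.** *For every formula $\varphi$ and every $R>0$, the following functions of $Y$ are definable:*

(a) $\displaystyle\int_{U(n)^m}\varphi(U,Y)\,dU$;

(b) $\mathbb E\,\varphi(\hat S_n,Y)$;

(c) $\displaystyle P_R\varphi(Y):=n^{-2}\log\int_{B_R}e^{-n^2\varphi(X,Y)}\,dX+m\log n$.

Say that $s$ is *generic over $x$* if $\varphi(s,x)=\lim_n\mathbb E\varphi(\hat S_n,X_n)$ for all formulas $\varphi$, where $(X_n)$ lifts $x$. Such an $s$ exists in $\mathcal Q$ and is a standard semicircular family free from $x$ (§4). The heat flow is
$$x(t)=x+\sqrt t\,s .$$

**Corollary B.** *The type of $x(t)$ depends only on $t$ and the type of $x$. In the random matrix filtration $(Q_t)$ of [J4], every chronological formula is, on each ball of $Q_0$, a uniform limit of ordinary formulas. Chronological types, their distance and their heat flow therefore coincide with the ordinary ones, and $\chi^{\mathcal U}_{\rm chron}=\chi$.*

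**Theorem C.**

(a) *For finite tuples $x,y$, we have $\chi(x,y)=\chi(x\mid y)+\chi(y)$.*

(b) *If $(x_0,x_1)$ is an optimal pair of $m$-tuples, then $t\mapsto N((1-t)x_0+tx_1)$ is concave on $[0,1]$.*

(c) *For all $m$-tuples $x,y$ and $0\le a<b$,*
$$d_W(x(b),y)^2-d_W(x(a),y)^2\le m\int_a^b\Big(1-\frac{N(y)}{N(x(t))}\Big)\,dt .$$

Part (b) replaces the maximum in [J3] by a sum, and it implies concavity of $\chi=m\log N$. Since $m(1-e^{-z/m})\le z$ and entropy increases along the flow, the right side of (c) is at most $(b-a)[\chi(x(b))-\chi(y)]$. This is the dimension-free EVI. (The factor $\frac12$ printed on its left side in [J4] corresponds to increments of variance $2t$.) By Corollary B, parts (b) and (c) thus strengthen the main theorems of [J4].

Both are sharp. The pair $(0,s)$ is optimal and $N(ts)=t\sqrt{2\pi e}$, so $e^{\chi/m'}$ is not geodesically concave for any $0<m'<m$. Equality holds in (c) for $x=0$ and $y=\lambda s$ with $\lambda>0$.

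Next, let
$$\operatorname{dcl}(y)=\{a\in\mathcal Q:\ a'\equiv_ya\Rightarrow a'=a\}$$
be the definable closure. It is a von Neumann algebra containing $W^*(y)$. Let $E_y$ be the trace-preserving conditional expectation onto it. Define the score and the metric slope by
$$\xi_t=t^{-1/2}E_{x(t)}s,\qquad |\nabla\chi|(y)=\sup_{y'\not\equiv y}\frac{(\chi(y')-\chi(y))_+}{d_W(y,y')}.$$
By concavity, this supremum equals the usual local slope.

**Theorem D.** *For every $m$-tuple $x$ and every $t>0$,*
$$\frac{d^+}{dt}\chi(x(t))=\tfrac12\|\xi_t\|_2^2=\tfrac12|\nabla\chi|(x(t))^2 .$$
*Moreover, $t\mapsto N(x(t))^2$ is concave on $[0,\infty)$, and*
$$\chi(x)=\frac m2\log(2\pi e)+\frac12\int_0^\infty\Big(\frac m{1+t}-\|\xi_t\|_2^2\Big)dt .\tag{2}$$

Formula (2) is Voiculescu's formula for $\chi^*$ with $W^*(x(t))$ replaced by $\operatorname{dcl}(x(t))$. So the unification that fails for laws by [O] holds for types.

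**Corollary E.** *Suppose $\chi^*(x)>-\infty$, and put*
$$\Delta(x)=\frac12\int_0^\infty\big\|E_{x(t)}s-E_{W^*(x(t))}s\big\|_2^2\,\frac{dt}t .$$
*Then $\chi^*(x)-\chi(x)=\Delta(x)$, and*
$$\chi^*(x)-\chi_V^{\mathcal U}(x)=\min\{\Delta(x'):\ x'\in\mathcal Q_{\rm sa}^m\text{ has the same moments as }x\}.$$
*For Voiculescu's original limsup entropy, the same formula holds with the minimum also taken over $\mathcal U$.*

Theorems C and D also hold relative to any fixed countable tuple $w$, with all types, entropies, distances and definable closures taken over $w$.

We do not decide whether $\chi_V^{\mathcal U}$ depends on $\mathcal U$. The theory of $\mathcal Q$ does, by Alekseev and Thom [AT].

## 2. Proof of Theorem A

We use the following standard facts; see [FHS, J2].

- **(M1)** Łoś's theorem: $\varphi([X_n])=\lim_n\varphi(X_n)$.
- **(M2)** Formulas with Lipschitz connectives, called *Lipschitz formulas*, are bounded and $\|\cdot\|_1$-Lipschitz on each ball, uniformly in the algebra. On each product of balls, countably many of them are uniformly dense in all formulas.
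- **(M3)** $\mathcal Q$ is countably saturated. That is, a set of conditions $\varphi(\cdot,y)=0$ over a countable tuple $y$ has a solution in a given ball if each finite subset has arbitrarily good approximate solutions there. In particular, a bounded sequence of tuples has a subsequence whose types over $y$ converge to a realized type.
- **(M4)** If $y\equiv y'$, then for each $x$ there is $x'$ with $(x',y')\equiv(x,y)$.

By (M3) and (M4), the infimum defining $d_W$ is attained, even with one tuple prescribed, and $d_W$ is a metric on types.

Definable functions are closed under continuous connectives, substitution of polynomials, suprema and infima over balls, and limits in the seminorms of the definition. We may quantify over self-adjoint balls by taking real parts. We may quantify over unitaries by writing $U=e^{iA}$ with $\|A\|\le\pi$ and approximating the exponential by polynomials.

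The three operations in Theorem A are contractions for the uniform norm. So it suffices to treat Lipschitz formulas, and each part, once proved, applies to all definable $\varphi$.

### 2.1 Haar integrals

The next lemma is a continuous version of Lautemann's proof of the Sipser–Gács theorem that BPP lies in the polynomial hierarchy [L].

**Lemma 2.1.** *There is an absolute constant $C$ with the following property. If $G=U(n)^m$, $k\ge2$, and $f:G\to\mathbb R$ is $L$-Lipschitz for $\|\cdot\|_2$, then*
$$0\le\inf_{V_1,\dots,V_k\in G}\ \sup_{U\in G}\ \frac1k\sum_{i=1}^kf(V_iU)-\int_Gf\ \le\ CL\sqrt{\frac{m\log k}k}.$$

*Proof.* Averaging over $U$ gives the first inequality.

For the second we use concentration of measure [MM]. There is an absolute $c>0$ such that every function $F$ on a product of copies of $U(n)$ that is $\ell$-Lipschitz for $\|\cdot\|_2$ satisfies
$$\mathbb P(F\ge\mathbb EF+r)\le2e^{-cn^2r^2/\ell^2}.$$
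For fixed $U$, the function $F_U(V)=\frac1k\sum_if(V_iU)$ on $G^k$ has mean $\int f$ and Lipschitz constant $L/\sqrt k$. Taking $r=L\sqrt{m\log(27k)/(ck)}$ gives
$$\mathbb P\Big(F_U\ge\int f+r\Big)\le2(27k)^{-mn^2}.$$

The group $G$ lies in a Euclidean ball of radius $\sqrt m$ and dimension $2mn^2$. It therefore has a $\sqrt{m/k}$-net with at most $(3\sqrt k)^{2mn^2}=(9k)^{mn^2}$ points. By the union bound, some $V$ satisfies $F_U(V)<\int f+r$ for every $U$ in the net. Since $U\mapsto F_U(V)$ is $L$-Lipschitz,
$$\sup_UF_U(V)\le\int f+r+L\sqrt{m/k}.\qquad\square$$

Apply the lemma to $f=\varphi(\cdot,Y)$. For fixed $k$ the inf–sup expression is definable. The error is uniform in $n$ and in $Y$ in a ball. This proves (a).

### 2.2 Gaussian integrals

Let $Y$ range over a fixed ball. For one self-adjoint matrix $A$ with $\|A\|\le3$ and spectral measure $\mu_A$, put
$$g_n(A,Y)=\int_{U(n)^m}\varphi\big((U_jAU_j^*)_{j\le m},Y\big)\,dU .$$
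This function is definable by (a). In the variable $A$ it is conjugation invariant and $K$-Lipschitz for $\|\cdot\|_2$, with $K$ independent of $n$ and $Y$. Ordering eigenvalues gives
$$|g_n(A,Y)-g_n(A',Y)|\le K\,W_2(\mu_A,\mu_{A'}).$$

Let $\rho(A)$ be the $W_2$-distance from $\mu_A$ to the semicircle law. By Stone–Weierstrass, $\rho$ is a uniform limit of polynomials in the moments of $A$. Let $D_n$ be the diagonal matrix of semicircle quantiles. Then
$$\Big|\inf_{\|A\|\le3}\big[g_n(A,Y)+K\rho(A)\big]-g_n(D_n,Y)\Big|\le K\rho(D_n)\xrightarrow[n\to\infty]{}0 .$$

Finally, $\hat S_n$ has the distribution of $(U_j\Lambda_jU_j^*)_j$, where the $\Lambda_j$ are its ordered eigenvalue matrices and the $U_j$ are independent Haar unitaries. Wigner's theorem gives $\mathbb E\|\Lambda_j-D_n\|_2\to0$. Hence $\mathbb E\varphi(\hat S_n,Y)-g_n(D_n,Y)\to0$ as $n\to\infty$, uniformly in $Y$. This proves (b).

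### 2.3 Free energies

We first remove the norm cutoff, by a Jacobian argument in the style of [V1, BB].

**Lemma 2.2.** *Let $f:B_R\to\mathbb R$ be $K$-Lipschitz for $\|\cdot\|_1$. Let $a>0$ and $L=R+2K+2/a$. For $X\in H_n^m$ put*
$$F(X)=\min_{X'\in B_R}\big\{f(X')-\tfrac12\|X'\|_2^2+L\|X-X'\|_1\big\},\qquad V(X)=F(X)+\tfrac12\|X\|_2^2 .$$
*Then $V\le f$ on $B_R$, and*
$$\int_{B_R}e^{-n^2f}\le\int_{H_n^m}e^{-n^2V}\le e^{n^2ma(K+1/R)}\int_{B_R}e^{-n^2f}.$$

*Proof.* Only the last inequality needs proof. Put
$$g(t)=\int_0^te^{-(|u|-R)_+/a}\,du,\qquad G(X)=\Big(\tfrac R{R+a}\,g(X_j)\Big)_{j\le m}.$$
Then $G$ is an injective $C^1$ map from $H_n^m$ into $B_R$.

The Jacobian of $A\mapsto g(A)$ is the product of the divided differences $g[\alpha,\beta]$ over all $n^2$ ordered pairs of eigenvalues. These satisfy
$$g[\alpha,\beta]\ge\min(g'(\alpha),g'(\beta))\ge g'(\alpha)g'(\beta).$$
With $\delta=\sum_j\operatorname{tr}_n(|X_j|-R)_+$, we obtain
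$$n^{-2}\log\operatorname{Jac}G(X)\ge-ma/R-2\delta/a,\qquad\|G(X)-X\|_1\le ma+\delta .$$

Let $X'$ attain the minimum in $F(X)$, and put $r=\|X-X'\|_1$. Pairing $X_j-X_j'$ with $\operatorname{sign}(X_j)1_{|X_j|>R}$ shows that $\delta\le r$. Also $\frac12\|X\|_2^2-\frac12\|X'\|_2^2\ge\langle X',X-X'\rangle\ge-Rr$. Hence
$$V(X)\ge f(X')+(L-R)r\ge f(G(X))-Kma+2r/a .$$
Therefore
$$e^{-n^2V(X)}\le e^{n^2ma(K+1/R)}\,e^{-n^2f(G(X))}\operatorname{Jac}G(X),$$
and integration finishes the proof. $\square$

Apply the lemma to $f=\varphi(\cdot,Y)$, with $Y$ in a fixed ball and $a$ small. Given $\varepsilon>0$, we get a definable function $F(X,Y)$ that is globally $L$-Lipschitz in $X$ for $\|\cdot\|_1$, with $L$ independent of $n$ and $Y$. The function $V=F+\frac12\|X\|_2^2$ satisfies
$$V\le\varphi\ \text{ for }X\in B_R,\qquad 0\le n^{-2}\log\int_{H_n^m}e^{-n^2V}dX+m\log n-P_R\varphi\le\varepsilon.\tag{3}$$
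Thus $P_R\varphi$ is within $\varepsilon$ of $\frac m2\log2\pi-J$, where
$$J(Y)=-n^{-2}\log\mathbb Ee^{-n^2F(S_n,Y)}.$$
It remains to show that $J$ is definable. We use the time discretization of [J4, §5.2], and suppress $Y$.

Let $Z_t$ be Brownian motion in $H_n^m$ with $Z_1\sim S_n$. The Borell–Boué–Dupuis formula [Bo, BD] says that
$$J=\inf_\alpha\mathbb E\Big[F\Big(Z_1+\int_0^1\alpha_t\,dt\Big)+\frac12\int_0^1\|\alpha_t\|_2^2\,dt\Big],$$
where $\alpha$ ranges over bounded progressively measurable controls. For Lipschitz $F$ this follows from Itô's formula applied to $u(t,X)=-n^{-2}\log\mathbb Ee^{-n^2F(X+Z_{1-t})}$; the optimal feedback $-\nabla u$ is bounded.

Fix $k$ and define
$$TF(X)=\inf_{\beta\in H_n^m}\Big\{\frac k2\|\beta\|_2^2+\mathbb EF(X+\beta+k^{-1/2}S_n)\Big\}.$$
By dynamic programming, $T^kF(0)$ is the infimum of
$$\mathbb E\Big[F\Big(Z_1+\sum_{i=1}^k\beta_i\Big)+\frac k2\sum_{i=1}^k\|\beta_i\|_2^2\Big]$$
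over bounded $\beta_i$ that are measurable at time $(i-1)/k$. These correspond to step controls, so $J\le T^kF(0)$.

Conversely, given $\alpha$, put $\gamma_i=\int_{(i-1)/k}^{i/k}\alpha_t\,dt$. Then $k\sum_i\|\gamma_i\|_2^2\le\int_0^1\|\alpha_t\|_2^2dt$. The delayed control $\beta_1=0$, $\beta_i=\gamma_{i-1}$ increases the cost by at most
$$L\sqrt m\,\|\gamma_k\|_2-\tfrac k2\|\gamma_k\|_2^2\le mL^2/2k .$$
So $0\le T^kF(0)-J\le mL^2/2k$.

Finally, $T$ preserves the class of definable functions that are $L$-Lipschitz in $X$ for $\|\cdot\|_1$. The Lipschitz bound is clear. If $\beta'$ is the truncation of $\beta$ at $L/k$, then
$$\tfrac k2(\|\beta\|_2^2-\|\beta'\|_2^2)\ge L\|\beta-\beta'\|_1,$$
so the infimum may be restricted to $B_{L/k}$. Replacing $S_n$ by $\hat S_n$ causes a uniformly vanishing error, and then (b) applies. Hence $T^kF(0)$ is definable for every $k$, and so is $J$. This proves Theorem A. $\square$

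## 3. Conditional entropy

**Lemma 3.1.** *We have*
$$\chi(x\mid y)=\inf_\varphi\big[\varphi(x,y)+P_R\varphi(y)\big],\tag{4}$$
*where $\varphi$ may range over Lipschitz formulas or over all definable functions. The value depends only on the type of $(x,y)$, and not on $R$ or the lift.*

*Proof.* The two infima agree by density. Restricting the integral in $P_R\varphi$ to the microstate space for $(\{\varphi\},\varepsilon)$ proves "$\le$".

For the converse, let $\Gamma_n$ be the microstate space for $(\Phi,\varepsilon)$, and put $\varphi=M\max_{\psi\in\Phi}|\psi-\psi(x,y)|$. Then $\varphi(x,y)=0$ and
$$P_R\varphi(y)\le\max\big\{\lim_nv_n(\Gamma_n),\ \lim_nv_n(B_R)-M\varepsilon\big\}.$$
Since $v_n(B_R)\le\frac m2\log(2\pi eR^2)$, letting $M\to\infty$ proves "$\ge$".

By Theorem A(c), the right side of (4) depends only on the type and on $R$. If $R'>R$, testing (4) at radius $R'$ with the function $V$ from (3) shows that the entropy at radius $R'$ is at most that at radius $R$. The reverse inequality is clear from (1). $\square$

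Formulas (1) and (4) give the following properties.

- Conditional entropy is upper semicontinuous in the type on bounded sets.
- If $y'$ consists of linear combinations of coordinates of $y$, then $\chi(x\mid y)\le\chi(x\mid y')$.
- If such a $y'$ has length $m$, then $\chi(\lambda x+y'\mid y)=\chi(x\mid y)+m\log\lambda$ for $\lambda>0$.

Taking $\varphi=\|X\|_2^2/2t$ in (4) also gives
$$\chi(x\mid y)\le\tfrac m2\log(2\pi t)+\|x\|_2^2/2t\qquad(t>0).\tag{5}$$

**Proof of Theorem C(a).** With Theorem A available, the argument of [J4, §5.3] applies. Let $P^X$, $P^Y$ and $P^{X,Y}$ denote $P_R$ in the indicated variables. Any parameters $w$ are carried along unchanged. By Fubini, $P^{X,Y}\varphi=P^Y(-P^X\varphi)$. Therefore
$$\varphi+P^{X,Y}\varphi=[\varphi+P^X\varphi]+[-P^X\varphi+P^Y(-P^X\varphi)].$$
Since $P^X\varphi$ is definable, (4) gives $\chi(x,y)\ge\chi(x\mid y)+\chi(y)$.

Conversely, given $\varphi(X,Y)$ and $\psi(Y)$, put $\theta=\varphi+P^X\varphi+\psi$. Then $P^X\theta=-\psi$, so
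$$\theta+P^{X,Y}\theta=[\varphi+P^X\varphi]+[\psi+P^Y\psi].$$
Taking infima gives the reverse inequality. $\square$

The next lemma is a conditional form of the variational principle in [J1].

**Lemma 3.2.** *Let $\Sigma$ be a set of formulas containing all moments of $X$. Define $\chi_\Sigma(x\mid y)$ by (1) with $\Phi\subset\Sigma$. Then*
$$\chi_\Sigma(x\mid y)=\max\{\chi(x'\mid y):\ \varphi(x',y)=\varphi(x,y)\text{ for all }\varphi\in\Sigma\}.$$
*In particular, for all $x,y,v$ there is $x'\equiv_yx$ with $\chi(x'\mid y,v)=\chi(x\mid y)$.*

*Proof.* The inequality "$\ge$" is clear, so assume $c=\chi_\Sigma(x\mid y)>-\infty$. Choose dense sequences $(\sigma_j)$ in $\Sigma$ and $(\varphi_j)$ in the set of all formulas.

Partition the microstate space for $(\{\sigma_1,\dots,\sigma_k\},1/k)$ into Borel cells on which each $\varphi_j(\cdot,Y_n)$, $j\le k$, oscillates by at most $1/k$. The number of cells can be bounded independently of $n$. A cell $C_{k,n}$ of largest volume then satisfies $\lim_nv_n(C_{k,n})\ge c$.

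Choosing points in these cells defines a tuple $x^{(k)}$ in $\mathcal Q$. By (M3), a subsequence converges in type over $y$ to some $x'$. This $x'$ agrees with $x$ on $\Sigma$, and in particular has the same norm. Each microstate space for $x'$ over $y$ contains $C_{k,n}$ for a suitable $k$ and $\mathcal U$-most $n$. Hence $\chi(x'\mid y)\ge c$.

For the last assertion, work over $(y,v)$ and let $\Sigma$ consist of the formulas that do not involve $v$. $\square$

## 4. Random matrix models and the heat flow

From now on, a countable tuple $w$ and a lift of it may be fixed in the background. We suppress both from the notation. All other tuples are finite.

A *model* of $x$ is a sequence of square-integrable random tuples $X_n$ whose truncations $X_n'$ at all sufficiently large $R$ satisfy
$$\mathbb E\|X_n-X_n'\|_2^2\to0,\qquad\varphi(X_n')\to\varphi(x)\ \text{ in probability, for every formula }\varphi.$$
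It is *bounded* if all $X_n$ lie in one $B_R$. A linear image of a model is a model of the corresponding linear image.

We will use the following principle repeatedly.

**(S)** *Let $Z_n$ be random tuples in a fixed ball, with $\varphi(Z_n)\to0$ in probability for all $\varphi$ in a set $\Sigma$ of formulas. Suppose a formula $\psi$ is nonnegative on the common zero set of $\Sigma$ in $\mathcal Q$. Then $\mathbb P(\psi(Z_n)<-\varepsilon)\to0$ for every $\varepsilon>0$.*

Indeed, otherwise sample points of $Z_n$ and (M1) would show that the conditions $\Sigma=0$ and $\psi\le-\varepsilon$ are approximately finitely satisfiable. This contradicts (M3).

Applying (S) to optimal couplings of the truncations shows that any models of $x$ and $y$ satisfy
$$\lim_nW_2(X_n,Y_n)\ge d_W(x,y),\tag{6}$$
where $W_2$ is the classical Wasserstein distance between distributions.

**Lemma 4.1** (compare [JP]). *If $(X_n,Y_n)$ is a model of $(x,y)$, then*
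$$\lim_nh_n(X_n\mid Y_n)\le\chi(x\mid y).$$
*If $\chi(x)>-\infty$, then $x$ has a bounded model with $\lim_nh_n(X_n)=\chi(x)$ in which each $X_n$ has a bounded density.*

*Proof.* Let $\varphi$ be a Lipschitz formula and take $V$ as in (3). Gibbs' inequality, applied conditionally on $Y_n$, gives
$$h_n(X_n\mid Y_n)\le\mathbb EV(X_n,Y_n')+\mathbb E\,P_R\varphi(Y_n')+\varepsilon .$$
In its first variable, $V$ is a Lipschitz function plus a quadratic. So replacing $X_n$ by $X_n'$ costs $o(1)$, and after this replacement $V\le\varphi$. By Theorem A(c), $\mathbb EP_R\varphi(Y_n')\to P_R\varphi(y)$. Now use (4).

For the second assertion, take a decreasing cofinal sequence of microstate spaces $\Gamma_{k,n}$. Let $X_n$ be uniform on $\Gamma_{k(n),n}$, where $k(n)\to\infty$ slowly enough that $v_n(\Gamma_{k(n),n})\ge\chi(x)-1/k(n)$ for $\mathcal U$-most $n$. $\square$

### Generic semicircular tuples

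For a Lipschitz formula $\varphi$, the Gaussian Poincaré inequality gives $\operatorname{Var}\varphi(\hat S_n,X)=O(n^{-2})$, uniformly for $X$ in a ball. By (M3), a generic $s$ over $x$ therefore exists. It is a standard semicircular family free from $x$, by Voiculescu's asymptotic freeness theorem.

By Theorem A(b), the type of $(x,s)$ depends only on that of $x$. The same theorem and the variance bound give a stronger statement.

**(G)** *If $X_n$ is any model of $x$ and $S_n$ is independent of it, then $(X_n,S_n)$ is a model of $(x,s)$.*

It follows that $(s,s')$ is generic over $x$ exactly when $s$ is generic over $x$ and $s'$ is generic over $(x,s)$. Real orthogonal changes of coordinates preserve genericity. Hence the heat flow is a semigroup on types.

Lemma 4.1 and (5) give $\chi(s\mid x)=\frac m2\log(2\pi e)$. Consequently
$$\tfrac m2\log(2\pi et)=\chi(x(t)\mid x)\le\chi(x(t))\le\tfrac m2\log(2\pi et)+\|x\|_2^2/2t .\tag{7}$$
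Adding independent noise increases classical entropy, so Lemma 4.1 and (G) show that $\chi(x(t))$ is nondecreasing on $[0,\infty)$. Upper semicontinuity then gives
$$\lim_{t\downarrow0}\chi(x(t))=\chi(x).\tag{8}$$

**Lemma 4.2.** *Every pair $(x,y)$ has a bounded model $(X_n,Y_n)$, each term having a bounded density, such that both $h_n(X_n)\to\chi(x)$ and $h_n(Y_n)\to\chi(y)$.*

*Proof.* If $\chi(x,y)>-\infty$, take the model of $(x,y)$ given by Lemma 4.1. By that lemma and the classical and free chain rules,
$$\lim_nh_n(Y_n)=\chi(x,y)-\lim_nh_n(X_n\mid Y_n)\ge\chi(x,y)-\chi(x\mid y)=\chi(y).\tag{9}$$
Lemma 4.1 also gives the reverse inequality. The same argument applies to $X_n$.

In general, apply this to $(x,y)+k^{-1/2}(s,s')$ with $(s,s')$ generic over $(x,y)$. These pairs have finite entropy by (7), are uniformly bounded, and converge to $(x,y)$. Their marginal entropies converge to $\chi(x)$ and $\chi(y)$ by (8). Diagonalize, letting $k=k(n)\to\infty$ slowly. $\square$

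### Proof of Corollary B

The first assertion was proved above. For the rest we use the following facts from [J4, §§4.2, 4.3, 6.1].

1. Chronological formulas are uniformly approximable on balls by *restricted* ones.
2. A restricted formula $\varphi$ has matrix versions $\Lambda_\varphi^{(n)}$. These are built from traces of polynomials in resolvents, using Lipschitz connectives, suprema and infima over balls, and expectations over increments distributed as $\sqrt t\,\hat S_n$.
3. The algebra $Q_0$ is elementarily equivalent to $\mathcal Q$. If $x\in Q_0^m$ is represented by random matrices $X_n$, then $\varphi(x)=\mathcal V([\Lambda_\varphi^{(n)}(X_n)]_n)$ for a fixed character $\mathcal V$ on the ultraproduct of the scalar random variables.
4. For large $R$, $\chi^{\mathcal U}_{\rm chron}$ is given by (1), with the $\Lambda^{(n)}_\varphi$ as test functions.

By Theorem A(b) and induction, each sequence $\Lambda_\varphi^{(n)}$ is definable. Given $R$ and $\varepsilon$, we can therefore find a restricted formula $\psi$ without increments or time shifts such that $|\Lambda_\varphi^{(n)}-\Lambda_\psi^{(n)}|\le\varepsilon$ on $B_R$ for all large $n$. Here we use that such $\psi$ and ordinary formulas approximate each other on balls, and that $\Lambda_\psi^{(n)}$ is plain evaluation in $M_n$.

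By fact 3, $|\varphi-\psi|\le\varepsilon$ on the $R$-ball of $Q_0$. This inequality is itself a chronological condition, so it passes to every chronologically equivalent filtration.

Thus ordinary and chronological types determine each other. This holds for pairs too, so the distances agree. The two families of microstate spaces are mutually cofinal, so the entropies agree by fact 4. Finally, both heat flows act on test functions by $\psi\mapsto\mathbb E\psi(\,\cdot+\sqrt t\,\hat S_n)$, so they agree. $\square$

## 5. Sharp concavity and the EVI

Put $N_n=e^{h_n/m}$. Euclidean space $\mathbb R^D$ satisfies the entropic curvature-dimension condition with parameters $(0,D)$, and its heat flow satisfies $\mathrm{EVI}_{0,D}$ [EKS]. Here $D=mn^2$, and adding $\sqrt t\,S_n$ runs the heat flow for time $t/2n^2$.

In our normalization these results read as follows. Let $X,Y$ be random tuples with finite second moments and finite entropy. If $(X,Y)$ is an optimal coupling, then
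$$N_n((1-r)X+rY)\ge(1-r)N_n(X)+rN_n(Y)\qquad(0\le r\le1).\tag{10}$$
If $S_n$ is independent of $X$, then
$$W_2(X+\sqrt tS_n,Y)^2-W_2(X,Y)^2\le m\int_0^t\Big(1-\frac{N_n(Y)}{N_n(X+\sqrt rS_n)}\Big)dr .\tag{11}$$

**Proof of Theorem C(b).** Put $x_t=(1-t)x_0+tx_1$ and $\ell=\|x_0-x_1\|_2$. The triangle inequality gives $d_W(x_a,x_b)=|b-a|\ell$. Fix $0\le a<b<1$.

We claim that every optimal pair whose members have the types of $x_a$ and $x_b$ has the same type as $(x_a,x_b)$. By (M4) we may take the pair to be $(u,x_b)$ with $u\equiv x_a$. Then
$$(1-a)\ell\le\|u-x_1\|_2\le\|u-x_b\|_2+\|x_b-x_1\|_2=(1-a)\ell .$$
Equality in the Hilbert space triangle inequality forces $u=x_a$, which proves the claim.

Take a model of $(x_a,x_b)$ as in Lemma 4.2. Let $(X_n,Y_n)$ be a classical optimal coupling of its two marginals. By optimality,
$$\lim_n\mathbb E\|X_n-Y_n\|_2^2\le\|x_a-x_b\|_2^2 .$$
By (S), $\|X_n-Y_n\|_2^2\ge\|x_a-x_b\|_2^2-\varepsilon$ with probability tending to one. Hence $\|X_n-Y_n\|_2\to\|x_a-x_b\|_2$ in probability. The claim and (S) now show that $(X_n,Y_n)$ is again a model of $(x_a,x_b)$.

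By Lemma 4.1 and (10),
$$N((1-r)x_a+rx_b)\ge\lim_nN_n((1-r)X_n+rY_n)\ge(1-r)N(x_a)+rN(x_b).$$
So $N(x_t)$ is concave on $[0,1)$. By symmetry it is concave on $(0,1]$, and hence on $[0,1]$. $\square$

**Proof of Theorem C(c).** All terms depend only on the separate types of $x$ and $y$, so assume that $(x,y)$ is optimal. Take a model as in Lemma 4.2. Then
$$\lim_nW_2(X_n,Y_n)\le d_W(x,y),\qquad N_n(Y_n)\to N(y).$$
By (G), $X_n+\sqrt tS_n$ is a model of $x(t)$. So (6) and Lemma 4.1 give
$$\lim_nW_2(X_n+\sqrt tS_n,Y_n)\ge d_W(x(t),y),\qquad\sqrt{2\pi et}\le\lim_nN_n(X_n+\sqrt tS_n)\le N(x(t)).$$
The integrand in (11) is nondecreasing in $r$. Bounding it by its value at $t$ and passing to the limit yields
$$d_W(x(t),y)^2-d_W(x,y)^2\le mt\Big(1-\frac{N(y)}{N(x(t))}\Big).$$
By the semigroup property, we may apply this on each interval of a partition of $[a,b]$ and sum. The resulting right-endpoint sums of a monotone function converge to the integral in (c). $\square$

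## 6. The de Bruijn identity

### 6.1 The definable closure

If $v'\equiv_yv$ and $a$ is a finite tuple from $\operatorname{dcl}(y)$, then (M4) gives
$$(v',a)\equiv_y(v,a).\tag{12}$$
It follows that $\operatorname{dcl}(y)$ is closed under $*$-polynomials and bounded $\|\cdot\|_2$-limits, so it is a von Neumann algebra. The next lemma uses a minimal-norm argument; compare [J2].

**Lemma 6.1.** *$E_yv$ is the element of least norm in the $\|\cdot\|_2$-closed convex hull $C$ of $\{v':v'\equiv_yv\}$.*

*Proof.* The set $C$ lies in an operator-norm ball, which is $\|\cdot\|_2$-complete. Let $c$ be its unique element of least norm.

Suppose $c'\equiv_yc$. Since $c$ is approximable by convex combinations of realizations of the type of $v$ over $y$, so is $c'$, by (M4). Thus $c'\in C$ and $\|c'\|_2=\|c\|_2$, which forces $c'=c$. By (M4) again, every coordinate of $c$ lies in $\operatorname{dcl}(y)$.

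By (12), $E_y$ is constant on $C$. Hence $c=E_yc=E_yv$. $\square$

Together with (M4), this shows that $\|E_yv\|_2$ depends only on the type of $(y,v)$.

### 6.2 The score is a supergradient

**Lemma 6.2.** *Suppose $\chi(x)>-\infty$. Let $t>0$ and $y=x(t)$. Then for every $m$-tuple $v$,*
$$\chi(y+v)\le\chi(y)+\langle\xi_t,v\rangle+\|v\|_2^2/2t .$$
*Consequently $|\nabla\chi|(y)\le\|\xi_t\|_2$.*

*Proof.* Put $c=\chi(x\mid y)$. The chain rule and (7) give
$$\chi(y)+c=\chi(x)+\tfrac m2\log(2\pi et),\tag{13}$$
so $c$ is finite. Call $x'$ *admissible for $v$* if $x'\equiv_yx$ and $\chi(x'\mid y,v)=c$. Admissible tuples exist by Lemma 3.2. Define
$$p(v)=\sup\{\langle x',v\rangle:\ x'\text{ admissible for }v\}.$$
This function is positively homogeneous and satisfies $|p(v)|\le\|x\|_2\|v\|_2$. By (M4) and Lemma 3.1, it depends only on the type of $v$ over $y$.

It is also subadditive. Let $x'$ be admissible for $v=v_1+v_2$. Lemma 3.2 gives $x''\equiv_{y,v}x'$ with $\chi(x''\mid y,v,v_1,v_2)=c$. By monotonicity, $x''$ is admissible for both $v_1$ and $v_2$. Hence
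$$\langle x',v\rangle=\langle x'',v\rangle\le p(v_1)+p(v_2).$$

So $p$ is convex and $\|\cdot\|_2$-continuous. Lemma 6.1 and (12) now give
$$p(v)\ge p(E_yv)=\langle x,E_yv\rangle=\langle E_yx,v\rangle.\tag{14}$$

Let $x'$ be admissible for $v$. Then $\chi(x'\mid y+v)\ge c$. By the chain rule and (5),
$$\chi(y+v)+c\le\chi(x')+\chi(y+v\mid x')\le\chi(x)+\tfrac m2\log(2\pi t)+\frac{\|y+v-x'\|_2^2}{2t}.$$
Since $\|y-x'\|_2^2=mt$, subtracting (13) yields
$$\chi(y+v)-\chi(y)\le t^{-1}\langle y-x',v\rangle+\|v\|_2^2/2t .$$
Take the infimum over admissible $x'$, and use (14) and $\xi_t=t^{-1}(y-E_yx)$. This proves the first assertion.

If $(y,y+v)$ is optimal, concavity gives, for $0<r\le1$,
$$\chi(y+v)-\chi(y)\le\frac{\chi(y+rv)-\chi(y)}r\le\|\xi_t\|_2\|v\|_2+\frac{r\|v\|_2^2}{2t}.$$
Letting $r\downarrow0$ bounds the slope. $\square$

### 6.3 A lower bound for classical Fisher information

Let $X_n$ be a bounded model of $x$, independent of $S_n$. Put
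$$I_n(t)=t^{-1}\,\mathbb E\big\|\mathbb E[S_n\mid X_n+\sqrt tS_n]\big\|_2^2 .$$
This is the normalized Fisher information of $X_n+\sqrt tS_n$. Classically, $I_n$ is nonincreasing, and de Bruijn's identity reads
$$\frac d{dt}h_n(X_n+\sqrt tS_n)=\tfrac12I_n(t).$$

**Lemma 6.3.** *For every $t>0$, $\lim_nI_n(t)\ge\|\xi_t\|_2^2$.*

*Proof.* Put $y=x(t)$ and $Y_n=X_n+\sqrt tS_n$. Let $S_n^1,\dots,S_n^k$ be conditionally independent copies of $S_n$ given $Y_n$. Then
$$\mathbb E\Big\|\frac1k\sum_iS_n^i\Big\|_2^2\le tI_n(t)+\frac mk .$$
By (G), each $(Y_n,S_n^i)$ is a model of $(y,s)$. By (M4) and Lemma 6.1, whenever $(y',s^i)\equiv(y,s)$ for all $i$, we have
$$\Big\|\frac1k\sum_is^i\Big\|_2\ge\|E_ys\|_2 .$$
Applying (S) to the truncations gives $\|E_ys\|_2^2\le t\lim_nI_n(t)+m/k$. Let $k\to\infty$. $\square$

### 6.4 Proof of Theorem D

Assume first that $\chi(x)>-\infty$. We claim that for $0<a<b$,
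$$\tfrac12\|\xi_b\|_2^2\ \le\ \frac{\chi(x(b))-\chi(x(a))}{b-a}\ \le\ \tfrac12|\nabla\chi|(x(a))^2\ \le\ \tfrac12\|\xi_a\|_2^2 .\tag{15}$$
The last inequality is Lemma 6.2.

*Step 1: the first inequality.* Take a bounded model with $h_n(X_n)\to\chi(x)$, as in Lemma 4.1. The model $(X_n,X_n+\sqrt tS_n)$ of $(x,x(t))$ has limiting entropy
$$\chi(x)+\tfrac m2\log(2\pi et)=\chi(x,x(t)).$$
The computation (9) therefore applies and gives
$$\lim_nh_n(X_n+\sqrt tS_n)=\chi(x(t))\qquad(t\ge0).\tag{16}$$
The classical de Bruijn identity, monotonicity of $I_n$ and Lemma 6.3 now give the first inequality in (15).

Costa's theorem [C] says that $t\mapsto N_n(X_n+\sqrt tS_n)^2$ is concave. By (16), $N(x(t))^2$ is concave too.

*Step 2: the second inequality.* Put $\Lambda=|\nabla\chi|(x(a))$ and $D(r)=d_W(x(a+r),x(a))$. The function $D$ is continuous. Theorem C(c) with $y=x(a)$ gives
$$D(r)^2\le\int_0^r[\chi(x(a+u))-\chi(x(a))]\,du\le\Lambda\int_0^rD(u)\,du .$$
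For $\delta>0$, the function $G(r)=\delta+\Lambda\int_0^rD$ satisfies $G'\le\Lambda\sqrt G$. Hence $D(r)\le\sqrt{G(r)}\le\sqrt\delta+\Lambda r/2$. Letting $\delta\downarrow0$, we get
$$\chi(x(a+r))-\chi(x(a))\le\Lambda D(r)\le\Lambda^2r/2 .$$
This proves (15). In particular, $\|\xi_t\|_2$ is nonincreasing.

*Step 3: right continuity of $\|\xi_t\|_2$.* Let $t_j\downarrow t>0$ and fix $k$. By Lemma 6.1, some finite convex combination of realizations of the type of $s$ over $x(t_j)$ has squared norm at most $t_j\|\xi_{t_j}\|_2^2+m/k$. Sample $k$ of its terms independently, according to their weights. Computing the variance shows that there are $s^{j,1},\dots,s^{j,k}\equiv_{x(t_j)}s$ with
$$\Big\|\frac1k\sum_is^{j,i}\Big\|_2^2\le t_j\|\xi_{t_j}\|_2^2+\frac{2m}k .$$
By (M3), along a subsequence these tuples converge in type over $(x,s)$ to some $(s^1,\dots,s^k)$. Since $x(t_j)\to x(t)$ in norm, each $s^i\equiv_{x(t)}s$. Lemma 6.1 gives
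$$t\|\xi_t\|_2^2\le t\lim_j\|\xi_{t_j}\|_2^2+2m/k .$$
Letting $k\to\infty$ and using monotonicity proves right continuity. Letting $b\downarrow a$ in (15) now proves the two differential identities of Theorem D.

*Step 4: arbitrary $x$.* Fix $0<\varepsilon<t$ and let $\tilde s$ be generic over $(x,s)$. Since $-\tilde s\equiv_{x(t)}\tilde s$, Lemma 6.1 gives $E_{x(t)}\tilde s=0$. Put
$$\alpha=\sqrt{\varepsilon/t},\qquad\beta=\sqrt{1-\varepsilon/t},\qquad s'=\alpha s-\beta\tilde s,\qquad s''=\beta s+\alpha\tilde s .$$
Then $x'=x+\sqrt\varepsilon s'$ has the type of $x(\varepsilon)$, and $s''$ is generic over $x'$. Moreover,
$$x'+\sqrt{t-\varepsilon}\,s''=x(t),\qquad(t-\varepsilon)^{-1/2}E_{x(t)}s''=\xi_t .$$
By (7), $\chi(x')$ is finite. The case already treated gives the differential identities at $t$, and concavity of $N(x(\cdot))^2$ on $[\varepsilon,\infty)$. By (8), concavity extends to $[0,\infty)$.

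*Step 5: integration.* The function $\chi(x(t))$ is concave and finite on $(0,\infty)$, hence locally Lipschitz there. By (8),
$$\chi(x)=\chi(x(T))-\frac12\int_0^T\|\xi_t\|_2^2\,dt .$$
By (7), $\chi(x(T))-\frac m2\log(1+T)\to\frac m2\log(2\pi e)$ as $T\to\infty$. This gives (2). $\square$

**Remark.** The functions in (16) are concave, so their derivatives converge wherever the limit is differentiable. For these entropy-maximizing models, $I_n(t)\to\|\xi_t\|_2^2$ for all but countably many $t$. This identifies a limit of classical Fisher informations of the kind that [J5] shows can exceed the free Fisher information.

### 6.5 Proof of Corollary E

Take $w$ empty. Since $s$ is a standard semicircular family free from $x$, the conjugate variables of $x(t)$ are $t^{-1/2}E_{W^*(x(t))}s$, by [V2]. By definition, $\chi^*(x)$ is the right side of (2) with these in place of $\xi_t$. As $W^*(x(t))\subset\operatorname{dcl}(x(t))$, Pythagoras' theorem gives $\chi^*(x)-\chi(x)=\Delta(x)$.

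The quantity $\chi^*$ depends only on moments. Lemma 3.2, with $\Sigma$ the set of moments, therefore gives the formula for $\chi_V^{\mathcal U}$.

Finally, the limsup entropy $\chi_V$ equals $\max_{\mathcal U}\chi_V^{\mathcal U}$. The inequality "$\ge$" is clear. If $\chi_V$ is finite, take a decreasing cofinal sequence of moment microstate spaces $\Gamma_{k,n}$, and choose $n_k\uparrow\infty$ with $v_{n_k}(\Gamma_{k,n_k})\ge\chi_V-1/k$. Any free ultrafilter containing $\{n_k:k\ge1\}$ then attains equality. $\square$
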